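# Sharp thresholds for reconstruction and rigidity in sparse random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Take any $n$ points in $\mathbb R^d$, $d\ge2$, with $o(n)$ of them on each hyperplane, and reveal each pairwise distance independently with probability $c/n$. We prove that a linear-size subset becomes uniquely determined exactly when $c$ passes the $d$-orientability threshold. No genericity is assumed. We also prove the conjecture of Lew, Nevo, Peled and Raz on the giant rigid component, and the conjecture of Krivelevich, Lew and Michaeli that random $k$-regular graphs are $d$-rigid for all $k\ge 2d$. These regular graphs are in fact generically globally rigid.

## 1. Introduction

Fix $d\ge 2$. A *configuration* is a tuple $V=(v_1,\dots,v_n)$ of distinct points of $\mathbb R^d$. Let $h=h(V)$ be the largest number of them on an affine hyperplane. A sequence of configurations is *diffuse* if $h=o(n)$. Examples are cubic grids and arbitrary subsets of a strictly convex plane curve. A configuration is in *general position* if $h\le d$, and *generic* if its coordinates are algebraically independent.

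Let $G$ be a graph on $[n]$. A set $S\subseteq[n]$ is *reconstructible* if every $U\in(\mathbb R^d)^n$ with the same edge lengths as $V$ has the same distances as $V$ within $S$. The framework $(G,V)$ is *globally rigid* if its whole vertex set is reconstructible. Our results hold whether or not $U$ is required to be injective.

A *flex* is a solution $x\in(\mathbb R^d)^n$ of the system $\langle v_i-v_j,x_i-x_j\rangle=0$, $ij\in G$. The matrix of this system is the *rigidity matrix*, and a *stress* is a linear dependence among its rows. The framework is *infinitesimally rigid* if every flex is trivial, that is, comes from an infinitesimal isometry. When $V$ spans $\mathbb R^d$, this means that the rank attains its maximum $dn-\binom{d+1}2$. A graph is *$d$-rigid*, or *generically globally rigid*, if its generic frameworks are infinitesimally rigid, or globally rigid, respectively.

Let $C$ be the vertex set of the $(d+1)$-core of $G$. Let $\hat C$, the *$((d+1)+d)$-core*, be obtained from $C$ by repeatedly adding vertices with at least $d$ neighbours in the current set. The $d$-orientability threshold $c_d$ is the value of $c$ at which the $(d+1)$-core of $G(n,c/n)$ has limiting average degree $2d$. For example, $c_2\approx3.588$ and $c_3\approx5.755$.

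### Previous results

Benjamini and Tzalik [1], improving on Barnes et al. [2], showed that for every configuration, $G(n,p)$ reconstructs $n-o(n)$ points if $pn\to\infty$. They asked for the sharp constant at which a giant reconstructible set appears, and for the threshold degree of random regular graphs. On the line the constant is $1$; see Portier [3] and Zakharov [4], following [5, 6].

For generic configurations in the plane, Kasiviswanathan, Moore and Theran [7] located the giant rigid component at $c_2$. Lew, Nevo, Peled and Raz [8] conjectured that $G[\hat C]$ is $d$-rigid for all $d$ and all $c>c_d$.

The best result towards this is due to Peled [9]. He proved that the generic rigidity matrix has independent rows for $c<c_d$. For $c>c_d$ he found its rank up to $o(n)$ and showed that the rigidity closure contains a giant clique. This does not give uniqueness of distances and, for $d\ge3$, does not give a rigid subgraph. Giant rigid subgraphs were known for sufficiently large $c$ [10].

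Krivelevich, Lew and Michaeli [11] conjectured that the uniform random $k$-regular graph $G_{n,k}$ is $d$-rigid for every $k\ge2d$. This was known for $d=2$, even with global rigidity [12], and for $k\ge501d$ [10]. Peled [9] proved that the rank is $dn-o(n)$ for $k\ge 2d$.

### New results

The configuration is always fixed before the graph is sampled, and $c,k,d$ are constants.

**Theorem 1.** *Let $V$ be diffuse and $G\sim G(n,c/n)$.*

*(a) If $c<c_d$, then w.h.p. $(G,V)$ has no nonzero stress, and every reconstructible set has size $o(n)$.*

*(b) If $c>c_d$, then w.h.p. there is $S\subseteq C$ with $|C\setminus S|=o(n)$ such that $(G[S],V|_S)$ is globally rigid and infinitesimally rigid. In particular, $S$ is a reconstructible set of linear size.*

In general position, a globally rigid framework on at least $d+2$ points has minimum degree at least $d+1$. So (b) then gives the asymptotic size of the largest globally rigid subframework.

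**Theorem 2.** *Let $V$ be in general position, $c>c_d$ and $G\sim G(n,c/n)$. Then w.h.p. the frameworks induced on $C$ and on $\hat C$ are infinitesimally rigid. In particular, $G[\hat C]$ is $d$-rigid.*

**Theorem 3.** *Let $G\sim G_{n,k}$.*

*(a) If $k\ge2d$ and $V$ is in general position, then w.h.p. $(G,V)$ is infinitesimally rigid. If $k\ge2d+1$, it is also globally rigid.*

*(b) If $k\ge 2d$, then w.h.p. $G$ is generically globally rigid in $\mathbb R^d$.*

*(c) If $3\le k<2d$ and $V$ is generic, then w.h.p. every reconstructible set has size $o(n)$.*

Theorems 2 and 3 prove the two conjectures above. Theorems 1 and 3 answer the two questions from [1], for diffuse and for generic configurations respectively.

We do not determine the threshold for non-diffuse configurations, where Theorem 1(b) can fail as stated. If half of the points lie on a hyperplane, then linearly many core vertices off it have all their neighbours on it, and each can be reflected.

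### Method

The main tool, Proposition 8, is a version of Maxwell's constraint count that holds simultaneously for all solutions of the distance equations. Each solution is an affine image of $V$ on a few large pieces. Apart from the edges explained by these pieces, it satisfies at most about $d$ random edges per remaining vertex.

This sharpens the zero-pattern argument of [1]. We replace the VC-dimension bound by Bézout's inequality and fingerprints in the style of Kleitman and Winston [13], which gives the exact coefficient $d$. The critical case $k=2d$ needs an additional switching argument.

## 2. Random graph preliminaries

Throughout, $G$ is $G(n,c/n)$ or $G_{n,k}$ with $k\ge3$. Write $e(Y)$ for the number of edges inside $Y$. For $M\subseteq S$, let $\partial_S(M)=e(S)-e(S\setminus M)$ be the number of edges of $G[S]$ meeting $M$.

In both models there is a constant $K$ such that, for every set $F$ of pairs,
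$$\mathbb P(F\subseteq G)\le (K/n)^{|F|}.\tag{1}$$
For $G_{n,k}$ this follows from the configuration model. There, $m$ given pairs of half-edges occur with probability at most $(2e/(kn))^m$, and the graph is simple with probability bounded below.

**Lemma 4.**

*(i) There is $\sigma>0$ such that w.h.p. $e(Y)\le1.1|Y|$ whenever $|Y|\le\sigma n$.*

*(ii) For fixed $m$, w.h.p. $e(Y)\le|Y|$ whenever $|Y|\le m$.*

*(iii) For every $\varepsilon>0$ there is $\gamma>0$ such that w.h.p. every set of at most $\gamma n$ vertices meets at most $\varepsilon n$ edges.*

*Proof.* By (1), the failure probabilities are at most $\sum_{m\le\sigma n}(en/m)^m(eKm/n)^{1.1m}$, $O(1/n)$ and $2^n(eK\gamma/\varepsilon)^{\varepsilon n}$ respectively. ∎

Put $\pi_j(\lambda)=\mathbb P(\mathrm{Poi}(\lambda)\ge j)$. It is known that $c_d>\min_{\lambda>0}\lambda/\pi_d(\lambda)$. For $c\ge c_d$, let $\lambda$ be the largest root of $\lambda=c\pi_d(\lambda)$, and put $\alpha=\pi_d(\lambda)$ and $\beta=\pi_{d+1}(\lambda)$. We use the following known facts about $G(n,c/n)$.

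* For $c\ge c_d$, w.h.p. the core has $(\beta+o(1))n$ vertices and $(c\alpha^2/2+o(1))n$ edges. It has $(e^{-\lambda}\lambda^{d+1}/(d+1)!+o(1))n$ vertices of degree $d+1$. Given its vertex set and degrees, it is uniformly distributed [14, 15].
* W.h.p. $\sum_i2^{\deg i}=O(n)$. Hence the configuration model on the core degrees is simple with probability bounded below [16].
* For $c<c_d$, w.h.p. $e(Y)\le d|Y|$ for every $Y$ [17, 18].

We also note that
$$\lambda\pi_d'(\lambda)/\pi_d(\lambda)<1.\tag{2}$$
Indeed, the reciprocal $\sum_{j\ge d}(d-1)!\lambda^{j-d}/j!$ is strictly increasing in $\lambda$. It equals $1$ at the minimiser of $\lambda/\pi_d(\lambda)$, and our root is larger than this minimiser.

In the regular case we put $C=[n]$. Statements about $C$ in $G(n,c/n)$ assume $c>c_d$.

**Lemma 5.**

*(i) For every $\gamma>0$ there is $\gamma'>0$ such that w.h.p. $e(Y,C\setminus Y)\ge\gamma'n$ for all $Y\subseteq C$ with $|Y|,|C\setminus Y|\ge\gamma n$.*

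*(ii) There is $\kappa>0$ such that w.h.p. $e(Y)+e(C\setminus Y)\ge\kappa n$ for all $Y\subseteq C$.*

*Proof.* Use the configuration model with $m=e(C)=\Theta(n)$ edges, and write $\mathrm H$ for entropy. All degrees are at least $3$. So a set with $2my$ half-edges, $y\le1/2$, contains at most $2my/3$ of the at most $2m/3$ vertices. There are at most $\exp(\frac23m\mathrm H(y,1-y)+O(1))$ such sets.

By Stirling's formula, exactly $2mz$ edges leave a given such set with probability
$$\exp\big(m[\mathrm H(y-z,z,z,1-y-z)-2\mathrm H(y,1-y)]+O(\log m)\big).$$
The first-moment exponent is therefore $\mathrm H(y-z,z,z,1-y-z)-\frac43\mathrm H(y,1-y)$. It is continuous, and it is negative both when $z=0<y$ and when $y=z=1/2$. These two cases give (i) and (ii). ∎

**Lemma 6.** *Let $G\sim G(n,c/n)$ and $\gamma>0$. There is $\zeta\in(0,1)$ such that w.h.p.:*

*(i) if $c<c_d$, then $e(Y)\le d|Y|-\zeta n$ whenever $|Y|\ge\gamma n$;*

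*(ii) if $c>c_d$, then $\partial_C(M)\ge d|M|+2\zeta n$ whenever $M\subseteq C$ and $|M|\ge\gamma n$.*

*Proof.* (i) Add random edges to reach some $c'\in(c,c_d)$. A given set of size at least $\gamma n$ w.h.p. gains $\Omega(n)$ edges. For small $\zeta$, a set violating (i) would then span more than $d|Y|$ edges, which w.h.p. does not happen at $c'$.

(ii) Put $\Phi(G)=\max_Y(e(Y)-d|Y|)$ and $\varphi(c)=c\alpha^2/2-d\beta$. Then $\varphi(c_d)=0$, and the identity $d\,\pi_{d+1}'=\lambda\pi_d'$ gives $\varphi'(c)=\alpha^2/2$.

We first show that $\Phi/n\to\varphi(c)$ in probability. An inclusion-minimal maximiser has no vertex of degree at most $d$, so it lies in $C$. An edge whose deletion lowers $\Phi$ lies in every maximiser. Russo's formula therefore gives
$$c\,\frac{\mathrm d}{\mathrm dc}\mathbb E\Phi\le\mathbb E\,e(C).$$
We have $\mathbb E\Phi=o(n)$ below $c_d$, and the derivative is always at most $n/2$. Integrating gives $\mathbb E\Phi\le(\varphi(c)+o(1))n$. On the other hand, $\Phi\ge0$, and taking $Y=C$ shows that w.h.p. $\Phi\ge(\varphi(c)-o(1))n$. This proves the convergence.

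Choose $\xi>0$ so small that $c(1-\xi)>c_d$ and
$$\varphi(c(1-\xi))\le\varphi(c)-\xi c\alpha^2/2+\xi\gamma/2.$$
Put $\zeta=\xi\gamma/8$. Suppose that $M$ violates (ii), and let $Y=C\setminus M$. Since $\partial_C(M)\ge|M|$, we have
$$e(Y)-d|Y|\ge(\varphi(c)-2\zeta-o(1))n,\qquad e(Y)\le(c\alpha^2/2-\gamma+o(1))n.$$
Delete each edge independently with probability $\xi$. W.h.p. the set $Y$ then shows that $\Phi\ge(\varphi(c(1-\xi))+\xi\gamma/4-o(1))n$ in the resulting graph. That graph is distributed as $G(n,c(1-\xi)/n)$, so this has probability $o(1)$. ∎

## 3. A Maxwell count for all solutions

From now on $V$ is diffuse. Let $\mathbb F$ be the field generated by its coordinates. For a real vector $y$, let $\operatorname{td}(y)$ be the transcendence degree of $\mathbb F(y)$ over $\mathbb F$.

### Fingerprints

**Lemma 7.** *Let $(f_e)_{e\in\Omega}$ be polynomials over $\mathbb F$ of degree at most $2$ in $\nu$ variables, indexed by a finite ordered set. Put $Z(y)=\{e:f_e(y)=0\}$. There are families $\mathcal Z_I$, for $I\subseteq\Omega$, each consisting of at most $2^{|I|}$ subsets of $\Omega$, with the following property. For every $y\in\mathbb R^\nu$ and $F\subseteq Z(y)$ there are $I$ and $Z\in\mathcal Z_I$ with*
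$$I\subseteq F\subseteq Z\subseteq Z(y),\qquad |I|\le\nu-\operatorname{td}(y).$$

*Proof.* Start with $Y=\mathbb C^\nu$ and $I=\emptyset$, and scan $F$ in order. If $f_e$ vanishes on $Y$, do nothing. Otherwise add $e$ to $I$, and replace $Y$ by an irreducible component of $Y\cap\{f_e=0\}$ containing $y$. At the end, let $Z=\{e:f_e|_Y=0\}$. The inclusions are clear.

Each replacement lowers $\dim Y$ by one. The final variety is defined over $\overline{\mathbb F}$ and contains $y$, so $\nu-|I|=\dim Y\ge\operatorname{td}(y)$.

By Bézout's inequality [19], the components available in a replacement have total degree at most $2\deg Y$. The set $I$ determines the sequence of polynomials used. So at most $2^{|I|}$ final varieties can arise with a given $I$. ∎

Suppose that $\Omega$ is a set of pairs. A union bound over $I$, $Z$ and $t$ further edges in $Z\setminus I$, using (1), gives
$$\mathbb P\big(\exists y:\ |Z(y)|\le s,\ |Z(y)\cap G|\ge\nu-\operatorname{td}(y)+t\big)\le\Big(1+\frac{2K}n\Big)^{|\Omega|}\frac{(Ks/n)^t}{t!}.\tag{3}$$

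### Pieces

We treat flexes and competing configurations together. For $\theta\in\{0,1\}$ and $x\in(\mathbb R^d)^n$, put
$$f_{ij}(x)=\langle v_i-v_j,x_i-x_j\rangle+\tfrac\theta2|x_i-x_j|^2,\qquad A(x)=\{ij:f_{ij}(x)=0\}.$$
For $\theta=0$, the inclusion $H\subseteq A(x)$ says that $x$ is a flex of $H$. For $\theta=1$, it says that $V+x$ and $V$ have the same edge lengths on $H$. We will often use the following immediate observation.

**(★)** *If $x_i\ne0$, then the points $v_j$ with $x_j=0$ and $ij\in A(x)$ lie on one hyperplane. If $\theta=0$, this hyperplane also contains $v_i$.*

Lift the vertex $i$ to
$$w_i=\big(1,\ v_i,\ x_i,\ \langle v_i,x_i\rangle+\tfrac\theta2|x_i|^2\big)\in\mathbb R^{2d+2}.$$
Then $f_{ij}(x)=[w_i,w_j]$ for the nondegenerate symmetric bilinear form
$$[(r,v,x,s),(r',v',x',s')]=rs'+r's-\langle v,x'\rangle-\langle v',x\rangle-\theta\langle x,x'\rangle.$$
Orthogonality of subspaces refers to this form. Projecting to the first $d+1$ coordinates shows that a subspace of dimension at most $d$ contains at most $h$ lifts.

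A *decomposition* of $x$ is a possibly empty family of disjoint *pieces* $X_1,\dots,X_r\subseteq[n]$, each of size greater than $h$, whose lifts span distinct $(d+1)$-dimensional subspaces $E_1,\dots,E_r$. Write $X=\bigcup_aX_a$. Each $E_a$ projects isomorphically onto the first $d+1$ coordinates. Hence $x_i=P_a(v_i)$ on $X_a$ for some affine map $P_a$.

A pair $ij$ is *structural* if $i\in X_a$, $j\in X_b$ and $E_a\perp E_b$, where $a=b$ is allowed. By dimension, $E_a\perp E_b$ means $E_b=E_a^\perp$. So each piece is orthogonal to at most one piece.

**Proposition 8.** *Fix $\varepsilon>0$ and $\theta$. W.h.p. every $x\in(\mathbb R^d)^n$ has a decomposition with the following properties.*

*(i) For every $S\subseteq[n]$, the number of non-structural edges of $G[S]\cap A(x)$ is at most*
$$d|S\setminus X|-\operatorname{td}(x|_S)+\varepsilon n.$$

*(ii) If $|A(x)|\ge\delta n^2$ with $\delta\ge\varepsilon$, then $|X|\ge(\delta/4)^{d+2}n$.*

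*Proof.* We begin with two deterministic facts.

**(A)** *If $E_a\not\perp E_b$, then at most $2hn$ pairs of $A(x)$ join $X_a$ to $X_b$.*

The proper subspace $E_a\cap E_b^\perp$ of $E_a$ contains at most $h$ lifts. Every other lift in $E_a$ is orthogonal to at most $h$ lifts in $E_b$.

**(B)** *If $\delta n\ge4h$ and at least $\delta n^2$ pairs of $A(x)$ meet a set $R$, then some $(d+1)$-dimensional subspace contains the lifts of at least $(\delta/4)^{d+2}n$ vertices of $R$.*

At least $\delta n/2$ vertices of $R$ have degree at least $\delta n/2$ in $A(x)$. Each of them has at least $(\delta n/2-h)^{d+1}\ge(\delta n/4)^{d+1}$ ordered $(d+1)$-tuples of neighbours with independent lifts. By averaging, one such tuple has at least $(\delta/4)^{d+2}n$ common neighbours in $R$. Take the orthogonal complement of its lifts.

*Choice of scales.* By Lemma 4(iii), choose $J$ such that w.h.p. every set of at most $n/J$ vertices meets at most $\varepsilon n/2$ edges. Put $\eta_0=(\varepsilon/4)^{d+2}$. Given $\eta_j$, choose $0<\delta_j\le\eta_j$ with
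$$(\eta_j^{-1}+2)\,e^K\,(8eK\delta_j/\varepsilon)^{\varepsilon/4}\le\tfrac12,\tag{4}$$
and put $\eta_{j+1}=(\delta_j/4)^{d+2}$.

*The decomposition.* Given $x$, partition $[n]$ greedily. At each step remove a largest set of remaining vertices whose lifts lie in a $(d+1)$-dimensional subspace. The sizes of the parts are nonincreasing.

For some $0\le j<J$, the union $W$ of the parts with sizes in $[\eta_{j+1}n,\eta_jn)$ has at most $n/J$ vertices. Take as pieces the parts of size at least $\eta_jn$. There are $r\le1/\eta_j$ of them, and their spans are distinct by maximality. Property (ii) follows from (B) applied to $[n]$.

Let $R=[n]\setminus(X\cup W)$. By (B) and the greedy choice, fewer than $\delta_jn^2$ pairs of $A(x)$ meet $R$. By (A), for large $n$, it follows that $A(x)$ has at most $2\delta_jn^2$ non-structural pairs avoiding $W$.

*The union bound.* Fix $j$, disjoint sets $X_1,\dots,X_r,S'$ with $r\le1/\eta_j$, and a symmetric relation on $[r]$ declaring which pairs are structural. For each $j$ there are $O((\eta_j^{-1}+2)^n)$ choices.

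Let $\Omega$ consist of the non-structural pairs in $X\cup S'$. Substitute $x_i=P_a(v_i)$ for $i\in X_a$. The functions $f_e$, $e\in\Omega$, become polynomials of degree at most $2$ in
$$y=(P_1,\dots,P_r,\ x|_{S'}),$$
which has $\nu=d|S'|+O(1)$ coordinates. Apply (3) with $s=2\delta_jn^2$ and $t=\lceil\varepsilon n/4\rceil$. Its right side is at most $e^{Kn}(8eK\delta_j/\varepsilon)^{\varepsilon n/4}$. By (4), w.h.p. the event in (3) occurs for none of our choices.

Now take any $x$ and $S$, with the decomposition above, and let $S'=S\cap R$. The corresponding $y$ satisfies $|Z(y)|\le s$ and $\operatorname{td}(y)\ge\operatorname{td}(x|_S)-d|S\cap W|$. So the edges counted in (i) that avoid $W$ number at most
$$\nu-\operatorname{td}(y)+t\le d|S\setminus X|-\operatorname{td}(x|_S)+\varepsilon n/4+O(1).$$
At most $\varepsilon n/2$ edges meet $W$. This proves (i). ∎

By diagonalisation, Proposition 8 holds with some $\varepsilon=\varepsilon_n\to0$. We use it in this form.

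**Lemma 9.** *There is $\gamma_0>0$ such that w.h.p. the following holds for every $x$ and every decomposition of $x$. If all but at most $\gamma_0n$ edges of $G[C]$ are structural, then some piece $X_a$ with $E_a=E_a^\perp$ contains all but at most $\sigma n$ vertices of $C$.*

*Proof.* Partition $C$ into *blocks*: the sets $C\cap(X_a\cup X_b)$ with $E_b=E_a^\perp$, where possibly $a=b$, and the remaining singletons. Structural edges lie within blocks. Choose $0<\gamma\le\min(\sigma,\kappa/3)$ such that w.h.p. $|C|\ge3\gamma n$. Take $\gamma_0<\min(\gamma',\kappa/2)$, with $\gamma'$ and $\kappa$ from Lemma 5.

If every block missed at least $\gamma n$ vertices of $C$, some union $Y$ of blocks would have $|Y|,|C\setminus Y|\ge\gamma n$. This contradicts Lemma 5(i). So some block $C\cap(X_a\cup X_b)$ misses fewer than $\gamma n$ vertices.

Suppose that $a\ne b$, and put $Y=C\cap X_a$. All structural edges in this block cross the cut $(Y,C\setminus Y)$. By Lemma 4(i), $e(Y)+e(C\setminus Y)\le\gamma_0n+1.1\gamma n<\kappa n$. This contradicts Lemma 5(ii). ∎

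If $E_a=E_a^\perp$, then $A(x)$ contains every pair in $X_a$, and the points of $X_a$ span $\mathbb R^d$. We may then *normalise* $x$ to vanish on $X_a$ without changing $A(x)$. For $\theta=0$ we subtract a trivial flex, and for $\theta=1$ we apply an isometry to $V+x$.

## 4. Below the threshold

For a graph $H$ on $[n]$, let $\operatorname{cl}(H)$ be the set of pairs whose rows lie in the row space of the rigidity matrix of $(H,V)$. An edge $e\in H$ is in the support of a stress exactly when $e\in\operatorname{cl}(H-e)$.

The flex space has a basis with entries in $\mathbb F$. Combining this basis with real coefficients algebraically independent over $\mathbb F$ gives a *generic flex* $x$. It satisfies $A(x)=\operatorname{cl}(H)$ and $\operatorname{td}(x)\ge dn-|E(H)|$.

**Lemma 10.** *W.h.p. no nonzero stress of $(G,V)$ is supported on at most $\sigma n$ vertices.*

*Proof.* Let $\Gamma$ be a component of the support of such a stress, with $m$ vertices. It has minimum degree at least $2$, and each vertex of degree $2$ is collinear with its neighbours.

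By Lemma 4(i), at most $0.2m$ vertices have degree above $2$, and a spanning tree omits between $1$ and $0.1m+1$ edges. So at least $0.6m-2$ vertices have degree $2$ in both $\Gamma$ and the tree. Mark the vertices with this property. There are at least $m/10$ of them, also when $m=3$.

Root the tree at a leaf and choose its labels from the root outwards. The child of a marked vertex lies on a known line, so it has at most $h$ possible labels. Choose also one omitted edge, giving $m$ edges in all. By (1), the expected number of such structures is at most
$$\sum_{m\ge3}4^m2^mm^2K^m(h/n)^{m/10}=o(1).\qquad∎$$

**Proof of Theorems 1(a) and 3(c).** Apply Proposition 8(i) with $S=[n]$ to a generic flex of $G$. Edges not inside $X$ are non-structural, so
$$|E(G)|-e(X)\le d(n-|X|)-(dn-|E(G)|)+o(n).$$
Thus $e(X)\ge d|X|-o(n)$. This forces $|X|=o(n)$: use Lemma 6(i) in the binomial case, and $e(X)\le(d-\frac12)|X|$ in the regular case. Proposition 8(ii) now gives $|\operatorname{cl}(G)|=o(n^2)$ w.h.p.

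In the binomial case, the expected number of edges in supports of stresses is
$$\frac cn\sum_e\mathbb P(e\in\operatorname{cl}(G-e))\le\frac cn\,\mathbb E|\operatorname{cl}(G)|=o(n).$$
By Markov's inequality and Lemma 10, w.h.p. there is no nonzero stress.

In both cases the rigidity matrix has constant rank near $V$, either because its rows are independent or because $V$ is generic. The nearby configurations with the same edge lengths therefore form a manifold whose tangent space is the flex space. A distance that is constant on this manifold belongs to a pair in $\operatorname{cl}(G)$. Hence every reconstructible set is a clique of $\operatorname{cl}(G)$, and has size $o(n)$. ∎

## 5. Above the threshold

We first control solutions that differ from $V$ on a small set. Fix $\zeta>0$. Call a nonempty set $M$ *loose* if, for some $\theta$, there is $x$ with support exactly $M$ such that $G\cap A(x)$ induces a connected graph on $M$ and has more than $(d+\zeta)|M|$ edges meeting $M$.

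**Lemma 11.** *If $\gamma_n\to0$, then w.h.p. the loose sets of size at most $\gamma_nn$ together cover $o(n)$ vertices.*

*Proof.* Fix $\theta$, a set $M$ of size $m\le\gamma_nn$, and a tree $T$ on $M$. Use Lemma 7 with $\Omega$ the set of pairs meeting $M$. The variables are the $dm$ coordinates of $x|_M$, and $x=0$ elsewhere. If $x$ has support exactly $M$, then (★) gives $|Z(x)|\le\mu mn$, where $\mu=\gamma_n+h/n\to0$.

Order $\Omega$ with the edges of $T$ first, each introducing a new vertex. If $F\supseteq T$, then the procedure in Lemma 7 puts all of $T$ into $I$. Indeed, when an edge $ij$ with new vertex $j$ is scanned, the current variety places no restriction on $x_j$. The polynomial $f_{ij}$ is nonconstant in $x_j$ for every value of $x_i$, so it does not vanish on that variety.

Suppose that $x$ witnesses that $M$ is loose and that $T\subseteq F=G\cap Z(x)$. Since $|I|\le dm$, at least $t=\lceil\zeta m\rceil$ edges of $F$ lie outside $I$. The union bound giving (3), restricted to $I\supseteq T$, bounds the probability of this by
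$$\Big(\frac{2K}n\Big)^{m-1}e^{2Km}\,\frac{(K\mu m)^t}{t!}\le\Big(\frac{2K}n\Big)^{m-1}e^{3Km}\mu^{\zeta m}.$$
There are at most $(en)^m$ choices of $(M,T)$. So, for a constant $K_1$, the expected number of covered vertices is at most $n\sum_{m\ge1}m(K_1\mu^\zeta)^m=o(n)$. ∎

**Proof of Theorem 1(b).** Fix $0<\gamma<\gamma_0/(2d+2)$ and take $\zeta$ from Lemma 6(ii). Let $L$ be the union of the loose sets of size at most $\varepsilon_nn/\zeta$. By Lemmas 11 and 4(iii), w.h.p. $L$ has $o(n)$ vertices and meets $o(n)$ edges.

Choose a maximal, possibly empty, set $B\subseteq C\setminus L$ with $\partial_{C\setminus L}(B)\le(d+\zeta)|B|$. Then $\partial_C(B)\le d|B|+\zeta n+o(n)$, so $|B|<\gamma n$ by Lemma 6(ii). Put $S=C\setminus(L\cup B)$. Maximality gives
$$\partial_S(M)>(d+\zeta)|M|\qquad\text{for every nonempty }M\subseteq S.\tag{5}$$
Also, $G[S]$ contains all but $(d+1)\gamma n+o(n)$ edges of $G[C]$.

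Take either value of $\theta$ and any $x$ with $G[S]\subseteq A(x)$. Decompose $x$ by Proposition 8. Edges meeting $S\setminus X$ are non-structural, so (5) gives $|S\setminus X|\le\varepsilon_nn/\zeta$. Hence $G[S]$ has $o(n)$ non-structural edges, and Lemma 9 applies. We obtain a piece $X_a$ with $E_a=E_a^\perp$ such that $M=S\setminus X_a$ has at most $\sigma n$ vertices.

The structural edges of $G[S]$ meeting $M$ lie inside $M\cap X$. By Lemma 4(i) and Proposition 8(i),
$$\partial_S(M)\le1.1|M\cap X|+d|M\setminus X|+\varepsilon_nn\le d|M|+\varepsilon_nn.$$
So $|M|\le\varepsilon_nn/\zeta$ by (5).

Normalise $x$ to vanish on $X_a$. Suppose that $x|_S\ne0$, and let $M'\subseteq M$ be a connected component of its support in $G[S]$. Let $x'$ equal $x$ on $M'$ and zero elsewhere. Every edge of $G[S]$ meeting $M'$ lies in $A(x')$. By (5), $M'$ is loose, which contradicts $S\cap L=\emptyset$.

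Thus $x|_S=0$. The two values of $\theta$ give infinitesimal and global rigidity. Finally, let $\gamma$ tend to zero sufficiently slowly. ∎

## 6. The whole core is rigid

**Proof of Theorem 2.** Let $x$ be a flex of $G[C]$. By Theorem 1(b), we may assume that its support has size $o(n)$. Suppose that the support is nonempty, and let $M$ be one of its connected components.

By (★) and general position, every vertex of $M$ has at most $d-1$ neighbours in $C\setminus M$. So $G[M]$ has minimum degree at least $2$, and its vertices of degree $2$ have degree exactly $d+1$ in the core. Call a connected subset of $C$ with these two properties *thin*.

*Small thin sets are short cycles.* Work in the configuration model of the core, with $\ell=2e(C)$ half-edges and $n_{d+1}$ vertices of degree $d+1$. The ratio $d(d+1)n_{d+1}/\ell$ tends to the left side of (2). So there is a constant $\rho<1$ such that, for all small $\varepsilon>0$ and large $n$,
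$$\frac{d(d+1)n_{d+1}}{\ell-4\varepsilon n}\le\rho.$$

Consider a thin set with $|M|\le\varepsilon n$ and $e(M)=|M|+j$, where $j\ge1$. By Lemma 4(i), we may assume $j\le\varepsilon n$. Then $G[M]$ is a subdivision of a multigraph of minimum degree at least $3$, with $a\le2j$ vertices and $a+j$ edges. We count such subdivisions as follows.

* The branch vertices and their used half-edges can be chosen in at most $(\sum_i2^{\deg i})^a/a!$ ways.
* These half-edges can be paired into the ends of paths in at most $(6j)^{a+j}$ ways.
* A path with given ends and $s$ interior vertices can be chosen in at most $(d(d+1)n_{d+1})^s$ ways. Each of its $s+1$ edges has conditional probability at most $1/(\ell-4\varepsilon n)$. Summing over $s$, each path contributes a factor $O(1/n)$.

So, for a constant $K_2$ independent of $\varepsilon$, the expected number of these sets is at most
$$\sum_{1\le j\le\varepsilon n}\ \sum_a\frac{(K_2n)^a}{a!}\Big(\frac{K_2j}n\Big)^{a+j}\le\sum_{1\le j\le\varepsilon n}\Big(\frac{e^{K_2^2}K_2\,j}n\Big)^j.$$
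This is $o(1)$ if $\varepsilon$ is small.

The remaining thin sets induce cycles. The expected number of length $s\le\varepsilon n$ is at most $\rho^s$. Since this is summable, it suffices to show, for each fixed $s$, that w.h.p. $M$ is not a cycle of length $s$.

*Short cycles do not flex.* Name the vertices of the cycle $1,\dots,s$. Each has $d-1$ further core neighbours, its *pins*, at which $x=0$. By Lemma 4(ii), the pins are distinct. The cycle and its pins form a graph with $sd$ vertices and $sd$ edges. By (1), it suffices to show that only $O(n^{sd-1})$ labelled copies of this graph admit a flex with support exactly the cycle.

Fix all labels except those of the pins of vertex $1$. For $2\le i\le s$, the pins of $i$ confine $x_i$ to a known line through the origin. By general position, this line is orthogonal to neither cycle edge at $i$. So the path $2,\dots,s$ determines $(x_2,\dots,x_s)$ up to a common scalar.

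Put $a=\langle x_2,v_1-v_2\rangle\ne0$ and $b=\langle x_s,v_1-v_s\rangle$. The two cycle edges at vertex $1$ show that $x_1$ is orthogonal to
$$z=b(v_1-v_2)-a(v_1-v_s)\ne0.$$
Since $x_1\ne0$, the vector $z$ and the $d-1$ vectors from $v_1$ to its pins are linearly dependent. Choose these pins one at a time. One of them must lie in a proper affine subspace determined by the earlier choices, which leaves at most $d$ possibilities for it. This gives the required bound.

Hence $x=0$, and the framework on $C$ is infinitesimally rigid. By (★), adding a vertex with at least $d$ neighbours preserves infinitesimal rigidity. This gives the result for $\hat C$. ∎

## 7. Random regular graphs

Let $G\sim G_{n,k}$, and let $V$ be in general position.

### Proof of Theorem 3(a) and (b) for $k\ge2d+1$

Let $G\subseteq A(x)$, for either value of $\theta$. Apply Proposition 8, and put $R=[n]\setminus X$. At least $k|R|/2$ edges meet $R$, and all are non-structural. So $|R|=o(n)$, and $G$ has $o(n)$ non-structural edges. By Lemma 9, we can normalise $x$ to have support of size at most $\sigma n$.

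If the support is nonempty, then by Lemma 4(i) one of its vertices has at most $2$ neighbours in it. That vertex has at least $k-2\ge d+1$ neighbours outside it, contradicting (★). So $x=0$. ∎

### Proof of Theorem 3(a) for $k=2d$

Here "rigid" means infinitesimally rigid at $V$. Put $D=\binom{d+1}2$. The graph has only $D$ more edges than rigidity requires.

Let $e_1,e_2,\dots$ be distinct uniformly random edges of $G$, randomly oriented as $e_i=(a_i,b_i)$. Put $G_t=G-\{e_1,\dots,e_t\}$. We prove the stronger statement that **$G_D$ is w.h.p. rigid**.

**Step 1.** *For fixed $t\ge0$ and $\delta>0$, w.h.p. either $G_t$ is rigid or $|\operatorname{cl}(G_t)|<\delta n^2$.*

Apply Proposition 8 to a generic flex $x$ of $G_t$, and suppose that $|A(x)|\ge\delta n^2$. Then $|X|=\Omega(n)$. Counting the edges of $G$ that meet $R=[n]\setminus X$ gives
$$d|R|+\tfrac12e(X,R)\le d|R|+\varepsilon_nn+t.$$
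By Lemma 5(i), $|R|=o(n)$. So $G$ has $o(n)$ non-structural edges. By Lemma 9, we can normalise $x$ to have support of size at most $\sigma n$.

Suppose that $M$ is a component of the support in $G_t$. W.h.p. the edges $e_1,\dots,e_t$ are disjoint. By (★), every vertex of $G_t[M]$ then has degree at least $d+1\ge3$, except that endpoints of the deleted edges may have degree $d\ge2$.

By Lemma 4(i), $M$ contains such an endpoint, and $3|M|-2t\le2.2|M|$. Also, $M$ contains a cycle. So some deleted edge is within distance $3t$ of a cycle of length at most $3t$. This has probability $o(1)$, because the expected number of such cycles is bounded. Hence $x=0$, and $G_t$ is rigid.

**Step 2.** *For fixed $t\ge2$,*
$$\mathbb P(e_1\in\operatorname{cl}(G_t))=\mathbb P(a_1a_2\in\operatorname{cl}(G_t))+o(1).\tag{6}$$

With probability $1-o(1)$, the vertices $a_1,b_1,a_2,b_2$ are distinct and $a_1a_2,b_1b_2\notin G$. On this event, replace $(a_1,b_1),(a_2,b_2)$ by $(a_1,a_2),(b_1,b_2)$. This switching is a measure-preserving involution on tuples $(G,e_1,\dots,e_t)$, and it leaves $G_t$ unchanged. This proves (6). Switchings were used for the rank of random regular digraphs in [20].

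**Step 3.** *W.h.p. $G_{D+2}$ has no nonzero stress.*

Take $t=D+3$. The graph $G-\{e_3,\dots,e_t\}$ has $dn-D-1$ edges, so it is not rigid. By Step 1, its closure w.h.p. has $o(n^2)$ pairs, and this closure contains $\operatorname{cl}(G_t)$.

Given $G,e_3,\dots,e_t$, the pair $a_1a_2$ is within $o(1)$ of uniform in total variation. So both sides of (6) are $o(1)$.

Now $e_1$ is a uniform edge of $H=G-\{e_2,\dots,e_t\}$, and $G_t=H-e_1$. Thus w.h.p. only $o(n)$ edges of $H$ lie in supports of stresses of $H$. By Lemma 10, none does. Finally, $H$ is distributed as $G_{D+2}$.

**Step 4.** *W.h.p. every nonzero stress of $G$ vanishes on only $o(n)$ edges.*

Suppose that some nonzero stress vanishes on at least an $\varepsilon$-fraction of the edges. With conditional probability at least $\varepsilon^{D+2}-o(1)$, it vanishes on all of $e_1,\dots,e_{D+2}$. It is then a stress of $G_{D+2}$. So Step 3 proves the claim.

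**Step 5.** *W.h.p. $G_D$ is rigid.*

For $0\le j<D$, the graph $G_j$ has more than $dn-D$ edges, so it has a nonzero stress. Choose one before exposing $e_{j+1}$. By Step 4, w.h.p. it is nonzero on $e_{j+1}$, so deleting that edge preserves the rank. Hence w.h.p.
$$\operatorname{cl}(G_D)=\operatorname{cl}(G).$$
Since $D\ge2$, w.h.p. $e_1\in\operatorname{cl}(G_2)$. By (6), w.h.p. $a_1a_2\in\operatorname{cl}(G)$. So w.h.p. $\operatorname{cl}(G)$ contains almost all pairs. By Step 1, $G$ is rigid, and therefore so is $G_D$. ∎

### Proof of Theorem 3(b) for $k=2d$

The case $d=2$ is proved in [12], so let $d\ge3$. Let $V$ be generic. We use two published theorems.

* **Connelly [21].** If $V$ is generic and $U$ has the same edge lengths on $G$, then every stress of $(G,V)$ is a stress of $(G,U)$.
* **Gortler, Gotsman, Liu and Thurston [22].** Let $H$ be $(d+1)$-connected and $V$ generic. If $U$ is an affine image of $V$ on every closed neighbourhood of $H$, then $U$ is an affine image of $V$.

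The use of vertex-deleted subgraphs below follows an idea of Tanigawa [23].

*Most vertices can be deleted.* Order the neighbours of vertex $n$ randomly as $a_1,b_1,\dots,a_d,b_d$. Delete $n$ and insert the edges $a_ib_i$. This is a bijection between the outcomes in which no $a_ib_i$ was already an edge, and the $2d$-regular graphs on $[n-1]$ with a list of $d$ disjoint oriented edges. Both restrictions hold w.h.p. in their respective models.

So $G-n$ is within $o(1)$ in total variation of the graph $G_d$ on $n-1$ vertices. Since $d\le D$, it is w.h.p. $d$-rigid. By symmetry and Markov's inequality, w.h.p. the set
$$L=\{i:G-i\text{ is not $d$-rigid}\}$$
has size $o(n)$.

*A large $(d+1)$-connected subgraph avoids $L$.* Write $N(B)$ for the external neighbourhood of $B$, and put $\sigma'=\sigma/(2d+1)$. For $|B|\le\sigma'n$, Lemma 4(i) gives
$$(2d-1.1)|B|\le e(B\cup N(B))\le1.1(|B|+|N(B)|).$$
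Since $d\ge3$, this implies $|N(B)|\ge(d+0.4)|B|$.

As in the pruning argument of [6], choose a maximal $B\subseteq[n]\setminus L$ with $|B|\le\sigma'n$ and $|N(B)\setminus L|\le d|B|$. Then $0.4|B|\le|L|$. So $S=[n]\setminus(L\cup B)$ has $n-o(n)$ vertices.

Suppose that deleting at most $d$ vertices disconnects $G[S]$, and let $Y$ be a smallest resulting component. Then $|Y|\le n/2$ and $|N(Y)\cap S|\le d$. Maximality of $B$ forces $|Y|>\sigma'n-|B|$. But only $o(n)$ edges of $G$ leave $Y$, contradicting Lemma 5(i). Hence $G[S]$ is $(d+1)$-connected.

*Uniqueness.* Let $U$ have the same edge lengths as $V$, and let $i\in S$. Consider any affine dependence on the closed neighbourhood of $i$, written as
$$\sum_{j\in N(i)}\omega_j(v_j-v_i)=0.$$
The functional $x\mapsto\sum_j\omega_j\langle v_j-v_i,x_j-x_i\rangle$ does not involve $x_i$, and it vanishes on trivial flexes. Since $G-i$ is rigid, it is a combination of the rows of $G-i$. So the weights $\omega_j$ extend to a stress of $(G,V)$.

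Connelly's theorem now gives $\sum_j\omega_j(u_j-u_i)=0$. Thus $U$ satisfies every affine dependence of $V$ on this neighbourhood, and so is an affine image of $V$ there. By [22] applied to $G[S]$, there are a matrix $P$ and a vector $p$ with $u_i=Pv_i+p$ for all $i\in S$.

The quadratic form $|Pz|^2-|z|^2$ vanishes on the edge vectors of $G[S]$. Among these are the vectors of $D$ disjoint edges, whose coordinates are algebraically independent. No nonzero quadratic form on $\mathbb R^d$ vanishes on $D$ such vectors. So $P$ is orthogonal.

After an isometry, $U$ therefore differs from $V$ on a set of $o(n)$ vertices. If this set were nonempty, Lemma 4(i) would give a vertex in it with at least $2d-2\ge d+1$ neighbours outside it, contradicting (★). Hence $U=V$. ∎
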